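# Finite dimensional representations of quantum groups in genus one

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We classify the irreducible finite dimensional $L$-operators of the Baxter–Belavin $R$-matrices, when the Planck constant has infinite order on the elliptic curve. They are indexed by Drinfeld divisors, and have the dimensions and tensor product multiplicities of Yangian modules. We deduce that, for $\tau$ of infinite order, the Feigin–Odesskii algebra $Q_{n,k}(E,\tau)$ has a nontrivial irreducible finite dimensional representation exactly when $n$ divides $(k+1)^2$, and we list these representations.*

## Introduction.

In [25], E. Sklyanin studied the relation
$$R_{12}(u-v)L_1(u)L_2(v)=L_2(v)L_1(u)R_{12}(u-v)\tag{0.1}$$
for Baxter's elliptic $R$-matrix. He showed that its simplest solutions are the representations of a quadratic algebra with four generators, and produced such representations in every finite dimension. With Belavin's $R$-matrices ([4]), the same relation defines the quantum group of $\mathfrak{gl}_m$ in genus one. Sklyanin's algebra later became the member $Q_{4,1}$ of the family $Q_{n,k}(E,\tau)$ of B. Feigin and A. Odesskii ([23], [22]).

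In [13], B. Enriquez and V. Rubtsov quantized $\mathfrak{sl}_2$ currents on curves of any genus. They constructed two-dimensional representations, and anticipated a theory of higher spins and tensor products parallel to that of V. Chari and A. Pressley ([6]). Their last example is the genus one Manin triple which underlies (0.1). There the Planck constant $\hbar$ can be given a numerical value, and one can ask for all finite dimensional representations.

In genus zero this question was answered with highest weights ([27], [12], [6]). That method is not available for (0.1), because the elliptic $R$-matrices do not commute with a torus. The irreducible finite dimensional representations were found for $Q_{3,1}$ in [2], and for $Q_{4,1}$ by S. P. Smith and J. Staniszkis in [26]. I. Cherednik constructed families of solutions of (0.1) by fusion ([8]). P. Etingof and O. Schiffmann compared the subcategory generated by the vector representations with its analogue for Felder's dynamical quantum group ([14]). S. Gautam and V. Toledano Laredo classified the irreducible representations of a dynamical elliptic quantum group, which does have weights ([15]). To our knowledge, no classification was available for (0.1) or for general $Q_{n,k}$; see [9] for the state of the question when $k=1$, $n\ge5$.

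In this paper we give both classifications, for all parameters of infinite order. We show that every irreducible, generically invertible, meromorphic solution of (0.1) is obtained by fusion, up to a one-dimensional factor. The solutions are then indexed by the $(m-1)$-tuples of effective divisors on $E$. Their dimensions, and the composition factors of their tensor products, are those of the Yangian modules with the corresponding Drinfeld polynomials (thm. 8).

We then apply this to $Q_{n,k}(E,\tau)$. Put $c=\gcd(n,k+1)$, $m=n/c$ and $\hbar=n\tau$. If $m$ does not divide $c$, the only irreducible finite dimensional representation is the trivial one. If $m$ divides $c$, the other ones correspond, up to rescaling, to the $m$-tuples of effective divisors of degree $c/m$ with two properties: each divisor is obtained from the preceding one by moving its points by nonnegative multiples of $\hbar$, and all the points add up to zero (thm. 9).

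The proof studies the singular points of $L(u)$ in place of weights. We first realize every $Q_{n,k}$ by a relation like (0.1), with two possibly different Belavin matrices. The kernel of $L$ at a singular point carries a new $L$-operator, and one zero of the quantum determinant moves by $\hbar$ in the process. We repeat this until each $\mathbb Z\hbar$-orbit contains at most one singular point. The Koszul complex and Abel's theorem then force the operator to be one-dimensional (prop. 6); this is the main step. To go back, we compare with the Yangian through the degenerate affine Hecke algebra, using ideas of [11], [17] and [18].

Points of finite order, and the algebras of [13] in genus at least two, are not treated here. It would be natural to try the same kernel construction on infinite dimensional modules, with a view to the primitive ideals of $Q_{n,k}$ and to the conjecture of [22] on its center.

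## 1. Green functions

*1. Stable bundles.*

Put $e(x)=e^{2\pi ix}$, $\Gamma=\mathbb Z+\mathbb Z\eta$ with $\operatorname{Im}\eta>0$, and $E=\mathbb C/\Gamma$. Let $\theta$ be the theta function with simple zeros on $\Gamma$ such that $\theta(u+1)=\theta(u)$ and $\theta(u+\eta)=-e(-u)\theta(u)$.

On $U=\mathbb C^r$ let $Sx_i=e(i/r)x_i$ and $Tx_i=x_{i+1}$, $i\in\mathbb Z/r$. Then $ST=e(1/r)TS$, and $S,T$ generate a finite group $\mathcal G$ acting irreducibly. For $d$ prime to $r$ and $a\in\mathbb C$, the conditions
$$s(u+1)=S^d s(u),\qquad s(u+\eta)=e(a-du/r)\,T^{-1}s(u)\tag{1.1}$$
define a bundle $X$ of rank $r$ and degree $d$ on $E$. We call such bundles *standard*. By Liouville's theorem they are simple, hence stable. Stable bundles with given coprime rank and degree are classified by their determinants ([3]).

For any bundle $X$ we put $X_\gamma=X\otimes\mathcal O([\gamma]-[0])$. For a standard bundle this replaces $a$ by $a+\gamma$.

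An isomorphism between standard bundles has the form $f(u)h$, with $f$ scalar and $h\in\mathcal G$. Indeed its class is a holomorphic $r\Gamma$-periodic map to the affine variety $PGL_r$. So it is constant, and it commutes with the classes of $S$ and $T$.

*2. The kernels $G^\gamma$.*

Let $g_1,g_2$ be invertible operators on an $r$-dimensional space, with $g_1g_2=e(-d/r)g_2g_1$. Up to conjugation and scalars, they are $S^d,T^{-1}$. Let $P$ be the flip. For $r\gamma\notin\Gamma$, there is a unique meromorphic function $G(u)=G^\gamma(u)\in\operatorname{End}(U\otimes U)$, with only simple poles on $\Gamma$ and residue $P$ at $0$, such that
$$G(u+1)=\operatorname{Ad}(g_1\otimes1)G(u),\qquad G(u+\eta)=e(\gamma)\operatorname{Ad}(g_2\otimes1)G(u).\tag{1.2}$$
To see this, expand the first factor in the basis $h=g_1^ig_2^j$. Each coefficient is a section of a nontrivial line bundle of degree zero, with a simple pole of prescribed residue. Since $P=\frac1r\sum h\otimes h^{-1}$, we get
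$$G^\gamma(u)=\frac1r\sum_h\kappa_h(u,\gamma)\,h\otimes h^{-1},\qquad \kappa_1(u,\gamma)=\frac{\theta'(0)\theta(u-\gamma)}{\theta(u)\theta(-\gamma)}.$$
The other $\kappa_h$ are obtained from $\kappa_1$ by translating $\gamma$ by the nonzero $r$-torsion points, up to exponential factors in $u$.

We call $G^\gamma$ the Green function of class $d$. It commutes with each $h\otimes h$. As a function of $\gamma$ it has simple poles on $\frac1r\Gamma$, with polar part $-1/(r\gamma)$ at $0$. For a standard bundle $X$ of degree $d$, it defines a meromorphic morphism on $E\times E$,
$$G^\gamma(x-y):X\boxtimes X_\gamma\longrightarrow X_\gamma\boxtimes X.\tag{1.3}$$

*3. Belavin's matrix and the algebras $Q_{n,k}$.*

Let $r\geq2$, put $\hbar=r\gamma$, and assume that $\hbar$ has infinite order in $E$. The function $G$ is Belavin's $R$-matrix; this description of it is that of [24]. Take the operator $R_\gamma(z)$ of [10] for $n=r$, $k\equiv-d$, and remove its scalar prefactor. By the transformation rules given there and the uniqueness above, the result is a constant multiple of $PG^\gamma(rz)$. Hence
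$$Q_{r,-d}(E,\gamma)=\Big(\bigoplus_j U^{\otimes j}\Big)\Big/(W),\qquad W=\operatorname{im}PG^\gamma(\hbar).\tag{1.4}$$
We use the following results of [10].

(A) $G$ satisfies the Yang–Baxter equation, and $G_{21}(u)G_{12}(-u)$ is scalar.

(B) $W=\ker G(-\hbar)$.

(C) The algebra (1.4) is Koszul, with Hilbert series $(1-t)^{-r}$.

Let $W_i\subset U^{\otimes j}$ denote $W$ placed in positions $i,i+1$, and put
$$\Lambda^j=\bigcap_iW_i,\qquad \mathcal S^j=U^{\otimes j}\Big/\sum_iW_i.$$
By (C), $\dim\Lambda^j=\binom rj$, and the Koszul complex with terms $\Lambda^i\otimes\mathcal S^{j-i}$ is exact for $j>0$.

Put $\kappa(u)=\kappa_1(u,\hbar)$. The scalar in (A) is an even elliptic function with polar part $-u^{-2}$, and it vanishes at $\pm\hbar$ by (B). So it equals $\kappa(u)\kappa(-u)$. The matrix $R=G/\kappa$ therefore satisfies
$$R(0)=P,\qquad R_{21}(u)R_{12}(-u)=1,$$
and its only poles are simple ones, on $\hbar+\Gamma$.

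## 2. Matrix realization of $Q_{n,k}$

*1. The relations.*

Let $n>k\ge1$ be coprime, and let $\tau$ have infinite order. Put
$$c=\gcd(n,k+1),\qquad n=mc,\qquad k+1=pc.$$
Choose $d$ with $pd\equiv1 \pmod m$, and put $d'=d-c$. Since $pd'\equiv-k$, the integer $d'$ is also prime to $m$. Let $X$ and $Y$ be standard bundles of rank $m$ and degrees $d'$ and $d$. Denote their Green functions by $G'$ and $G$. The space $H=\operatorname{Hom}(X,Y)$ has dimension $n$, and $f(u)\mapsto f(u-ms)$ identifies it with $\operatorname{Hom}(X,Y_{cs})$.

For $f,g\in H$ and a parameter $\beta$, put $\tilde g(u)=g(u+m\tau-m\beta)$ and
$$\rho_\beta(f\otimes g)=G^{c\beta}(x-y)\,[f(x)\otimes\tilde g(y)]-[\tilde g(x)\otimes f(y)]\,G'^{\,c\tau}(x-y).\tag{2.1}$$
Expressions of this kind describe the Feigin–Odesskii Poisson brackets in [16]. The residues cancel, so (2.1) is a holomorphic morphism $X\boxtimes X_{c\tau}\to Y_{c\beta}\boxtimes Y$. We may therefore write
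$$\rho_\beta(f\otimes g)=\sum f'(x-m\beta)\otimes g'(y+m\tau),$$
and define $\mathsf r(\beta)\in\operatorname{End}(H\otimes H)$ by $\mathsf r(\beta)(f\otimes g)=\sum f'\otimes g'$. The function $\mathsf r$ has only simple poles on $\frac1n\Gamma$, with polar part $-1/(n\beta)$ at $0$.

Let us compute its periodicity. Put $J_1(u)=S^{-1}$ and $J_\eta(u)=e(u/m)T^p$. For $\varpi=1,\eta$, (1.1) shows that $J_\varpi$ is an isomorphism $Y_b\to Y_{b+\varpi/m}$ for every $b$. Put $\epsilon=0$ if $\varpi=1$ and $\epsilon=1$ if $\varpi=\eta$, so that $J_\varpi(u+s)=e(\epsilon s/m)J_\varpi(u)$. The uniqueness of Green functions gives
$$G^{\gamma+\varpi/m}(x-y)=(J_\varpi(x)\otimes1)\,G^\gamma(x-y)\,(1\otimes J_\varpi(y)^{-1}).$$
Define operators on $H$ by $(\mathsf J_\varpi f)(u)=J_\varpi(u+\varpi/c)f(u+\varpi/c)$. Substituting in (2.1), we find
$$\rho_{\beta+\varpi/n}(f\otimes\mathsf J_\varpi g)=e(\epsilon\tau-\epsilon\beta)\,(J_\varpi(x)\otimes1)\,\rho_\beta(f\otimes g).$$
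Also $J_\varpi(x)f'(x-m\beta)=e(\epsilon\beta)(\mathsf J_\varpi f')(x-m\beta-\varpi/c)$. Hence
$$\mathsf r(\beta+\varpi/n)=e(\epsilon\tau)\,(\mathsf J_\varpi\otimes1)\,\mathsf r(\beta)\,(1\otimes\mathsf J_\varpi^{-1}).$$
Finally,
$$\mathsf J_1\mathsf J_\eta=e(1/n-p/m)\,\mathsf J_\eta\mathsf J_1=e(-k/n)\,\mathsf J_\eta\mathsf J_1.$$

We now transpose. The function $-P\,\mathsf r(v/n)^t$ satisfies (1.2) on $H^*$, with $\gamma=\tau$ and with $g_1,g_2$ the inverse transposes of $\mathsf J_1,\mathsf J_\eta$. It is thus the Green function of rank $n$ and class $-k$. By (1.4), the image of $\mathsf r(\tau)^t$ is the space of relations of $Q_{n,k}(E,\tau)$.

Let $f_i$ and $\ell_i$ be dual bases of $H$ and $H^*$, and put $L(u)=\sum f_i(u)\otimes\ell_i$. These relations read $\sum\rho_\tau(f_i\otimes f_j)\,\ell_i\ell_j=0$. We obtain:

**Proposition 1.** *Put $\gamma=c\tau$. A representation of $Q_{n,k}(E,\tau)$ on a finite dimensional space $M$ is the same as a holomorphic morphism $L:X\otimes M\to Y\otimes M$ such that*
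$$G^\gamma_{12}(x-y)L_1(x)L_2(y)=L_2(y)L_1(x)G'^{\,\gamma}_{12}(x-y).\tag{2.2}$$

When $m$ divides $c$ we have $G=G'$, and realizations of this type are known ([25], [8], [22]).

*2. Invertibility.*

**Proposition 2.** *If no nonzero vector of $M$ is killed by all the generators, then $\det L\not\equiv0$.*

**Proof.** Suppose that $K=\ker L\subset X\otimes M$ is nonzero. Let $\iota:B\to K$ be a stable subbundle of maximal slope. A stable subsheaf of $X\otimes M$ with the slope of $X$ has the form $X\otimes v$. By hypothesis $K$ contains no such subsheaf, so the slope of $B$ is smaller than that of $X$.

Consider
$$\Psi(x,y)=G'_{12}(x-y)\,(1\otimes\iota(y)):\ X_{-\gamma}\boxtimes B\longrightarrow(X\boxtimes X_{-\gamma})\otimes M.$$
Its residue on the diagonal is $v\otimes b\mapsto\iota(b)\otimes v$, which is killed by $L_1$. So $L_1(x)\Psi$ is holomorphic. By (2.2), it is killed by $L_2(y)$. For fixed $x$, its components are therefore morphisms $B\to K_{-\gamma}$.

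We claim that they are not all zero. Otherwise the first factor of $\Psi$, together with $M$, takes values in $K$. The slope inequality gives $\operatorname{Hom}(B,X_{-\gamma})\ne0$. All slopes of $K/B$ are at most that of $B$, so $\operatorname{Ext}^1(K/B,X_{-\gamma})=0$ by Serre duality. Hence there is $s:K\to X_{-\gamma}$ with $s\iota\ne0$. The trace of $s_1(x)\Psi(x,y)$ over the first factor is an elliptic function of $x$. It has at most one simple pole, at $x=y$, with residue $s\iota(y)$. This residue must vanish for every $y$, a contradiction.

So $B_\gamma$ is again a stable subbundle of $K$ of maximal slope, and so is every $B_{j\gamma}$, $j\ge0$. These bundles have distinct determinants. But they are all Jordan–Hölder factors of the maximal destabilizing subbundle of $K$, which is impossible. ∎

## 3. $L$-operators

*1. Definitions and periodicity.*

In sections 3 to 5, $U=\mathbb C^m$ with $m\ge2$, and $\hbar=m\gamma$ has infinite order. The integers $d,d'$ are prime to $m$, and objects of class $d'$ carry a prime.

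A *module of type $(d,d')$* is a finite dimensional space $M$, with a meromorphic function $L:\mathbb C\to\operatorname{End}(U\otimes M)$ such that $\det L\not\equiv0$ and
$$R_{12}(u-v)L_1(u)L_2(v)=L_2(v)L_1(u)R'_{12}(u-v).\tag{3.1}$$
No periodicity is assumed. A submodule is a subspace stable under the entries of $L$. The tensor product of modules of types $(d,d')$ and $(d',d'')$ has the $L$-operator $L_M(u)L_{M'}(u)$. The *vector module* $V(w)$ is $U$ with $L(u)=R(u-w)$. It is irreducible, because $R(0)=P$.

Let $M$ be irreducible, and let $\tilde L(u)$ be either $S^{-d}L(u+1)S^{d'}$ or $TL(u+\eta)T^{-1}$. By (1.2), relation (3.1) remains true with $\tilde L_1(u)$ in place of $L_1(u)$. At $u=v$ this gives $L_1^{-1}\tilde L_1=\tilde L_2L_2^{-1}$. Hence $\tilde L=LZ$, with $Z(u)\in\operatorname{End}M$. Comparing the two relations, we see that $Z(u)$ commutes with $L(v)$, so it is scalar.

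Thus $L$ defines a line subbundle of $\mathcal Hom(X,Y)\otimes\operatorname{End}M$, for standard bundles $X,Y$ of degrees $d',d$. Twisting $Y$ by the inverse of this line bundle, we get:

**Proposition 3.** *After multiplication by a scalar meromorphic function, the $L$-operator of an irreducible module is a holomorphic, nowhere zero morphism $X\otimes M\to Y\otimes M$. Here $X$ and $Y$ are standard, of degrees congruent to $d'$ and $d$ modulo $m$.*

*2. Socles.*

The next statement adapts the argument of [18].

**Proposition 4.** *Let $M$ be irreducible and $w\in\mathbb C$. Then $M\otimes V'(w)$ has a unique irreducible submodule $\sigma_wM$. It is the image of the leading Laurent coefficient of $L(u)^{-1}$ at $w$. If $M_1,M_2$ are irreducible and $\sigma_wM_1\simeq\sigma_wM_2$, then $M_1\simeq M_2$.*

**Proof.** Let first $M$ be any module, and let $A$ be this leading coefficient. By (3.1), $A$ is a morphism $V(w)\otimes M\to M\otimes V'(w)$, so its image is a submodule.

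Let $K\subset M\otimes V'(w)$ be a submodule, and let $M_0\subset M$ be the smallest subspace with $K\subset M_0\otimes U$. The space $U\otimes K$ is stable under $R'_{12}(u-w)^{-1}L_1(u)^{-1}$. Multiplying on the left by $R'_{12}$, we see that the entries of $L^{-1}$ preserve $M_0$. So $M_0$ is a submodule.

The space $U\otimes K$ is also stable under the leading coefficient $P_{12}A_1$. For $\sum x_i\otimes v_i\in K$ and $x\in U$, this operator sends $x\otimes\sum x_i\otimes v_i$ to $\sum x_i\otimes A(x\otimes v_i)$. Hence
$$A(U\otimes M_0)\subset K.\tag{3.2}$$
If $M$ is irreducible and $K\ne0$, then $M_0=M$, which proves the first two assertions.

For the last one, take $M=M_1\oplus M_2$, and let $K$ be the graph of an isomorphism $\sigma_wM_1\to\sigma_wM_2$. If $M_1\not\simeq M_2$, then $M_0=M$. Since $A$ is nonzero and block diagonal, (3.2) shows that $K$ meets one of the two summands. This is impossible for such a graph. ∎

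Suppose that $\dim M=1$, and normalize $L$ as in prop. 3. By (3.1), $\ker L(w)$ is a proper submodule of the irreducible module $M\otimes V'(w)$. So $L$ is an isomorphism $X\to Y$. By section 1.1, one-dimensional modules exist only for $d\equiv d'$, and they are the operators
$$\xi(u)=f(u)h,\qquad h\in\mathcal G,\quad f\ne0\ \text{ meromorphic}.\tag{3.3}$$
They form a group, and $\sigma_w(\xi\otimes M)=\xi\otimes\sigma_wM$.

*3. The quantum determinant.*

We recall this classical construction, since we need it for $d\neq d'$ as well. Put
$$L^{(j)}(u)=L_1(u)L_2(u+\hbar)\cdots L_j(u+(j-1)\hbar).$$
The residue of (3.1) at $u=v+\hbar$ shows that $L^{(2)}$ maps $W'\otimes M$ to $W\otimes M$. So $L^{(j)}$ induces maps
$$\Lambda'^j\otimes M\to\Lambda^j\otimes M,\qquad\mathcal S'^j\otimes M\to\mathcal S^j\otimes M,$$
and a morphism between the Koszul complexes of degree $j$, tensored with $M$. All these maps are invertible for generic $u$.

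Let $\omega$ and $\omega'$ span $\Lambda^m$ and $\Lambda'^m$. They are eigenvectors of $\mathcal G$. Define $\Delta(u)\in\operatorname{End}M$ by
$$L^{(m)}(u)(\omega'\otimes v)=\omega\otimes\Delta(u)v.$$
It is multiplicative in tensor products.

Let us compute it for $L=G$. It commutes with $\mathcal G$, so it is scalar. In the product $G_{10}(u)\cdots G_{m0}(u+(m-1)\hbar)$, the residue of the $j$-th factor, $j\ge2$, occurs through
$$G_{j-1,0}(-\hbar)P_{j0}=P_{j0}\,G_{j-1,j}(-\hbar).$$
It is applied to a vector whose positions $j-1,j$ lie in $W$, so it vanishes by (B). Hence $\Delta$ has only simple poles on $\Gamma$. Its multipliers are $1$ and $e(\hbar)$, so $\Delta=C\kappa$ for a constant $C\ne0$.

For a general module, applying (3.1) $m$ times now gives
$$C\,\Delta(u)L(v)=C'\,L(v)\Delta(u).$$
So the ratios $\Delta(u)\Delta(u_0)^{-1}$ commute with $L$. This proves:

**Proposition 5.** *On an irreducible module, $\Delta(u)$ is a scalar function times a constant invertible operator. For $L(u)=G(u-w)$, the divisor of this function on $E$ is $[w+\hbar]-[w]$.*

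## 4. Reduction to dimension one

Let $M$ be irreducible, with $L:X\otimes M\to Y\otimes M$ holomorphic and $X,Y$ standard. We allow $L$ to have zeros. The scalar function in prop. 5 has an effective divisor $\chi$ on $E$.

*1. Moving the singular points.*

Suppose that $L(w)$ is not invertible. Then $L^{-1}$ has a pole at $w$, so $\sigma_wM\subset\ker L(w)$. Normalize the $L$-operator of $\sigma_wM$ as
$$L_1(u)\,G'_{12}(u-w).$$
Its residue at $w$ is $L_1(w)P_{12}=P_{12}L_2(w)$, which vanishes on $U\otimes\sigma_wM$. So it is a holomorphic morphism $X_{-\gamma}\otimes\sigma_wM\to Y\otimes\sigma_wM$. By prop. 5, the divisor $\chi$ is replaced by
$$\chi-[w]+[w+\hbar].$$
This divisor is effective, so $w$ was a point of $\chi$.

In each $\mathbb Z\hbar$-orbit which meets $\chi$, choose a point $w_\alpha$, in such a way that $\chi$ is supported in $\bigcup_\alpha(w_\alpha-\mathbb Z_{\ge0}\hbar)$. Apply the above operation as long as $L$ has a singular point different from all the $w_\alpha$. Each step brings one point of $\chi$ closer to its $w_\alpha$, so the process stops.

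We may therefore assume that $L$ is invertible on $E$ outside the $w_\alpha$. Then
$$\chi=\sum_\alpha\sum_{j=0}^{m-1}\nu_{\alpha j}\,[w_\alpha-j\hbar].$$
In the next two subsections we fix a lift $w\in\mathbb C$ of one $w_\alpha$, and omit the index $\alpha$.

*2. Monotonicity.*

Let $\Omega^i\subset U^{\otimes i}$ be the smallest subspace such that $\omega'\in U^{\otimes(m-i)}\otimes\Omega^i$. Since $\mathcal G$ acts irreducibly on $U$, we have $\Omega^1=U$. For the same reason the tensor $\omega'\in U\otimes\Lambda'^{m-1}$ has rank $m$, so $\Omega^{m-1}=\Lambda'^{m-1}$. As $\omega'$ also lies in $\Lambda'^{m-1}\otimes U$, it follows that
$$\Omega^{i+1}\subset\Omega^i\otimes U\qquad(1\le i<m).$$

Let $\mu_i$ be the order of vanishing at $w$ of $L^{(i)}(u)$ on $\Omega^i\otimes M$. We have $L^{(i+1)}(u)=L^{(i)}(u)L_{i+1}(u+i\hbar)$, so $\mu_{i+1}\ge\mu_i$. In $L^{(m)}(u-j\hbar)$, the $j$ leftmost factors are invertible at $u=w$. Therefore $\nu_j=\mu_{m-j}$, and
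$$\nu_0\ge\nu_1\ge\dots\ge\nu_{m-1}=\operatorname{ord}_wL.\tag{4.1}$$

*3. The order of the ordinary determinant.*

Let $a_j$ be the number of zeros on $w+\mathbb Z\hbar$, counted with multiplicity, of the determinant of $L^{(j)}$ on $\Lambda'^j\otimes M$. Define $b_j$ in the same way with $\mathcal S'^j\otimes M$. These numbers are unchanged when $u$ is shifted by $\hbar$. Put
$$a(t)=\sum_{j=1}^m(-1)^ja_jt^j,\qquad b(t)=\sum_{j\ge1}b_jt^j.$$

For an isomorphism between two fixed exact complexes, the alternating product of the determinants is a constant. On $\Lambda'^i\otimes\mathcal S'^{j-i}\otimes M$, the map $L^{(j)}(u)$ is the product $L^{(i)}(u)L^{(j-i)}(u+i\hbar)$. So the Koszul complexes give
$$a(t)(1-t)^{-m}+(1-t)^m\,b(t)=0.\tag{4.2}$$

Let $q$ be the order of the pole of $L^{-1}$ at $w$. The inverse of $L^{(j)}$ has at most $j$ poles on the orbit, each of order at most $q$. The same holds for the induced map on the quotient. Hence
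$$0\le b_j\le jq\,\dim(\mathcal S^j\otimes M)=O(j^m).$$
The rational function $b(t)$ thus has a pole of order at most $m+1$ at $t=1$. By (4.2), $a(t)$ is divisible by $(1-t)^{m-1}$. It is also divisible by $t$ and has degree at most $m$. So $a(t)=-a_1t(1-t)^{m-1}$, and in particular $a_1=a_m$. This means that
$$\operatorname{ord}_w\det L=\dim M\cdot(\nu_0+\dots+\nu_{m-1}).\tag{4.3}$$

*4. Abel's theorem.*

Put $c=\deg Y-\deg X$. For some constant $s$ we have
$$L(u+1)=S^dL(u)S^{-d'},\qquad L(u+\eta)=e(s-cu/m)\,T^{-1}L(u)T.$$
Up to roots of unity, the multipliers of $\Delta$ are then $1$ and $e\big(ms-cu-c(m-1)\hbar/2\big)$. So the multipliers of
$$\det L\big(u+\tfrac{m-1}2\hbar\big)\big/\det\Delta(u)$$
are roots of unity, and a power of this function is elliptic. By Abel's theorem, the sum of its divisor is a torsion point. By (4.3), the $w_\alpha$ cancel in this sum, which equals
$$\dim M\cdot\hbar\,\sum_\alpha\sum_{j=0}^{m-1}\nu_{\alpha j}\Big(j-\frac{m-1}2\Big).$$
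Since $\hbar$ has infinite order, the double sum is zero.

By (4.1), each inner sum is nonpositive, and it vanishes only if $\nu_{\alpha j}$ is independent of $j$. So $\nu_{\alpha j}=\nu_\alpha$ for all $j$. Then $L$ vanishes to order $\nu_\alpha$ at $w_\alpha$, and $\det L$ vanishes to order exactly $m\nu_\alpha\dim M$.

With $D=\sum\nu_\alpha[w_\alpha]$, the map $L$ is therefore an isomorphism $X(D)\otimes M\to Y\otimes M$. By stability, it is the tensor product of an isomorphism $X(D)\to Y$ and a constant operator on $M$. Since $M$ is irreducible, $\dim M=1$.

For a finite sequence $\mathbf w$ of points, let $\sigma_{\mathbf w}$ be the composite of the corresponding operations $\sigma_w$. We have proved:

**Proposition 6.** *For each irreducible module $M$ there is a sequence $\mathbf w$ such that $\dim\sigma_{\mathbf w}M=1$. Its terms may be taken in any set of representatives of $\mathbb C/\Gamma$. In particular, there is no nonzero module of type $(d,d')$ unless $d\equiv d'\pmod m$.*

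## 5. Comparison with the Yangian

We now take $d=d'$. Fix a set $\Sigma\subset\mathbb C$ of representatives of $\mathbb C/\Gamma$ such that $\Sigma+\hbar=\Sigma$. We treat together the elliptic matrix $R$ and the rational one,
$$R^{\rm rat}(u)=\frac{u-\hbar P}{u-\hbar}.$$
Both are unitary solutions of the Yang–Baxter equation with $R(0)=P$. Both are regular at the points $a-b$ with $a,b\in\Sigma$, except for a simple pole at $\hbar$. Prop. 4 holds in the rational case with the same proof.

*1. Two functors.*

The following construction is Drinfeld's functor ([11]), written with $R$-matrices as in [17].

Let $\varphi_i$ be the Coxeter generators of $\mathfrak S_t$. The degenerate affine Hecke algebra $\mathcal H_t$ is the subalgebra of $\mathbb C(z_1,\dots,z_t)\rtimes\mathfrak S_t$ generated by the $z_i$ and by
$$s_i=\frac{z_i-z_{i+1}-\hbar}{z_i-z_{i+1}}\,\varphi_i+\frac{\hbar}{z_i-z_{i+1}}.$$
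It is finite over its center $\mathbb C[z]^{\mathfrak S_t}$. It has global dimension at most $t$, being a filtered deformation of $\mathbb C[z]\rtimes\mathfrak S_t$.

By a *Hecke module* we mean a finite dimensional right $\mathcal H_t$-module on which the $z_i$ have eigenvalues in $\Sigma$. We denote induction by $N\circ N'$, and the characters of $\mathcal H_1$ by $\mathbb C_w$. We use two standard facts ([19]; [28], [20]):

- every simple $\mathcal H_{t+1}$-module embeds in some $N\circ\mathbb C_w$ with $N$ simple;
- the Grothendieck group is spanned by products of *segments*, which are the characters with $s_i=-1$ and $z_{i+1}=z_i+\hbar$.

Put $\mathcal T_t=\bigoplus_{a\in\Sigma^t}U^{\otimes t}[[z-a]]$. After passing to fractions, the operators
$$(\varphi_i\psi)(z)=R_{i,i+1}(z_i-z_{i+1})\,P_{i,i+1}\,\psi(\dots,z_{i+1},z_i,\dots)$$
satisfy the Coxeter relations. The $s_i$ preserve $\mathcal T_t$: the pole of $R$ is cancelled, and $\varphi_i\psi-\psi$ vanishes on $z_i=z_{i+1}$. By the Yang–Baxter equation, this action of $\mathcal H_t$ commutes with
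$$L(u;z)=R_{01}(u-z_1)\cdots R_{0t}(u-z_t).$$
So each Hecke module $N$ gives a module
$$F(N)=N\otimes_{\mathcal H_t}\mathcal T_t,$$
whose $L$-operator we denote by $L_N$. We write $F^{\rm ell}$ and $F^{\rm rat}$ to distinguish the two cases. From the definition, $F(\mathbb C_w)=V(w)$ and $F(N\circ N')=F(N)\otimes F(N')$.

The functors $F$ are exact. Indeed, let $\mathfrak m$ be a maximal ideal of the center, and let $\mathcal T$ be the corresponding summand of $\mathcal T_t$. It is free of finite rank over the completed center, a regular local ring of dimension $t$. So over the completion of $\mathcal H_t$ we have
$$\operatorname{pd}\mathcal T+t=\operatorname{pd}(\mathcal T/\mathfrak m\mathcal T)\le t,$$
and $\mathcal T$ is projective.

For a segment $N$ of length $j$, evaluating $s_i+1$ at $z_i-z_{i+1}=-\hbar$ gives
$$F(N)=U^{\otimes j}\Big/\sum_i\operatorname{im}\,(R(-\hbar)P)_{i,i+1}.$$
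In the rational case this is the $j$-th exterior power. In the elliptic case, the transpose of $R$ is the $R$-matrix of class $-d$. By (B), the dual of $F(N)$ is then the space $\Lambda^j$ of that class. Both spaces have dimension $\binom mj$. Since products of segments span the Grothendieck group,
$$\dim F^{\rm ell}(N)=\dim F^{\rm rat}(N)\quad\text{for every Hecke module }N.\tag{5.1}$$

*2. Simple modules.*

**Proposition 7.** *Let $N$ be a simple Hecke module with $F(N)\ne0$, and let $w\in\Sigma$.*

*(a) The elliptic and rational operators $L_N$ have the same order at $w$, and so do their inverses.*

*(b) $F(N)$ is irreducible in both cases.*

*(c) There is a simple Hecke module $N'$ such that $F(N')\simeq\sigma_wF(N)$ in both cases.*

**Proof.** The elements $\vartheta_i=(z_i-z_{i+1}-\hbar)\varphi_i$ belong to $\mathcal H_{t+1}$, and
$$\vartheta_1\cdots\vartheta_t=\prod_{i=2}^{t+1}(z_1-z_i-\hbar)\cdot\varphi_1\cdots\varphi_t,\qquad
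\vartheta_t\cdots\vartheta_1=\prod_{i=1}^{t}(z_i-z_{t+1}-\hbar)\cdot\varphi_t\cdots\varphi_1.$$
These two elements intertwine the subalgebras $\mathcal H_t\otimes\mathcal H_1$ and $\mathcal H_1\otimes\mathcal H_t$. With $C_j=\mathbb C[z]/(z-w)^j$, they define morphisms
$$\Theta_j:N\circ C_j\to C_j\circ N,\qquad\Theta_j':C_j\circ N\to N\circ C_j.$$
On $\mathcal T_{t+1}$, the element $\varphi_1\cdots\varphi_t$ acts as $L(z_1;z_2,\dots,z_{t+1})$ composed with a cyclic permutation. Hence $F(\Theta_j)$ and $F(\Theta'_j)$ are the operators
$$\pm\pi(z)L_N(z)\quad\text{and}\quad\pm\pi'(z)L_N(z)^{-1}\pmod{(z-w)^j}.$$
Here $\pi$ and $\pi'$ are the scalar polynomials by which $\prod_i(z-z_i-\hbar)$ and $\prod_i(z-z_i+\hbar)$ act on $N$. By exactness and (5.1), a morphism is killed by $F^{\rm ell}$ if and only if it is killed by $F^{\rm rat}$. This proves (a).

We prove (b) and (c) by induction on $t$; (b) is clear for $t=0$. Assume that $F(N)$ is irreducible. Let $j$ be the order of $\pi'L_N^{-1}$ at $w$. Identify $\mathbb C_w$ with the socle of $C_{j+1}$, and put
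$$N''=\operatorname{im}\Theta'_{j+1}\cap(N\circ\mathbb C_w).$$
By exactness and prop. 4, $F(N'')=\sigma_wF(N)$ in both cases. So $N''$ has exactly one composition factor $N'$ not killed by $F$, and this gives (c).

Now let $N_0\subset N\circ\mathbb C_w$ be simple, with $F(N_0)\ne0$. By prop. 4, $F(N_0)$ contains $F(N'')$, so $F(N_0\cap N'')\ne0$. Hence $N_0\subset N''$, and $F(N_0)=\sigma_wF(N)$ is irreducible. Every simple $\mathcal H_{t+1}$-module not killed by $F$ is such an $N_0$, so (b) holds for $t+1$. ∎

*3. The classification.*

The modules $F^{\rm rat}(N)$ have rational $L$-operators with $L(\infty)=1$, so they are modules over the Yangian of $\mathfrak{gl}_m$. We recall what is known about these ([12]; [7], ch. 12; [21]).

An irreducible one has a highest weight $(\lambda_1(u),\dots,\lambda_m(u))$. It consists of the eigenvalues of the diagonal entries of $L$ on the vector killed by the entries above the diagonal. One has
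$$\frac{\lambda_i(u)}{\lambda_{i+1}(u)}=\frac{\Pi_i(u+\hbar)}{\Pi_i(u)},\tag{5.2}$$
and the monic Drinfeld polynomials $\Pi_i$ classify the irreducible modules up to one-dimensional factors. Let $\mathcal B$ be the set of classes for which all the roots of the $\Pi_i$ lie in $\Sigma$. These are exactly the classes of the composition factors of the products $V(w_1)\otimes\cdots\otimes V(w_t)$ with $w_i\in\Sigma$. They include both duals of each $V(w)$, $w\in\Sigma$.

Projecting the roots to $E$, we identify $\mathcal B$ with the set of $(m-1)$-tuples $\Pi$ of effective divisors on $E$. By prop. 7, $\mathcal B$ consists of the classes of the nonzero $F^{\rm rat}(N)$ with $N$ simple.

For $w\in\Sigma$, the operation $\sigma_w$ is surjective on $\mathcal B$. Indeed, given $M'$, take an irreducible quotient $M$ of $M'\otimes V(w)^\vee$, for the appropriate dual. Then $M'$ embeds in $M\otimes V(w)$, so $M'\simeq\sigma_wM$.

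Write $M\sim M'$ if $M'\simeq\xi\otimes M$ with $\xi$ one-dimensional. Say that a sequence $\mathbf w$ in $\Sigma$ *reduces* an irreducible module $M$ if $\dim\sigma_{\mathbf w}M=1$. We have the following four facts.

1. In either theory, if $\mathbf w$ reduces $M$, then it reduces $M'$ if and only if $M'\sim M$ (prop. 4).
2. A sequence reduces $F^{\rm ell}(N)$ if and only if it reduces $F^{\rm rat}(N)$ (prop. 7 and (5.1)).
3. Every irreducible elliptic module is reduced by some sequence (prop. 6).
4. Every sequence reduces some class of $\mathcal B$, since the $\sigma_w$ are surjective.

By the first three facts, $F^{\rm ell}(N)\sim F^{\rm ell}(N')$ if and only if $F^{\rm rat}(N)\sim F^{\rm rat}(N')$. By all four, every irreducible elliptic module is equivalent to some $F^{\rm ell}(N)$. If $\xi\otimes M\simeq M$, then applying a sequence which reduces $M$ gives $\xi=1$.

For each $\Pi\in\mathcal B$, choose a simple $N$ such that $M^{\rm rat}(\Pi)=F^{\rm rat}(N)$ has class $\Pi$, and put $M(\Pi)=F^{\rm ell}(N)$. The composition factors of tensor products are read, in both theories, from those of $N\circ N'\circ\cdots$. Altogether:

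**Theorem 8.** *Let $\hbar$ have infinite order in $E$. Consider the finite dimensional meromorphic solutions of (0.1), for a Belavin matrix of size $m$, with $\det L\not\equiv0$.*

*(a) Every irreducible solution is isomorphic to $\xi\otimes M(\Pi)$, for a unique $(m-1)$-tuple $\Pi$ of effective divisors on $E$ and a unique operator $\xi$ of the form (3.3).*

*(b) Each $M(\Pi)$ is irreducible, and embeds in a tensor product of vector modules. Its dimension is that of the Yangian module $M^{\rm rat}(\Pi)$.*

*(c) Up to one-dimensional factors, the composition factors of $M(\Pi)\otimes M(\Pi')\otimes\cdots$ have the same labels and multiplicities as those of $M^{\rm rat}(\Pi)\otimes M^{\rm rat}(\Pi')\otimes\cdots$.*

In particular, these dimensions are computed by Kazhdan–Lusztig polynomials ([1]). Part (c) covers all tensor products of irreducible solutions. Indeed $h^{\otimes t}$ commutes with $\mathcal H_t$ on $\mathcal T_t$, which gives $F^{\rm ell}(N)\otimes\xi\simeq\xi\otimes F^{\rm ell}(N)$.

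## 6. Finite dimensional representations of $Q_{n,k}$

We return to the notation of section 2, so that $\gamma=c\tau$ and $\hbar=n\tau$. We choose $X$ and $Y$ with $\det Y\simeq\det X\otimes\mathcal O(c[0])$. A representation is called trivial if all the generators act by zero.

If $m=1$, then (2.2) says that $Q_{n,k}$ is the polynomial ring on $H^0(E,\mathcal O(n[0]))$, and the theorem below is clear. Let $m\ge2$.

By props. 1 and 2, the nontrivial irreducible representations are the irreducible modules of type $(d,d')$ whose $L$-operator is a holomorphic morphism $X\otimes M\to Y\otimes M$. By prop. 6, there are none unless $m$ divides $d-d'=c$. Since $p$ is prime to $m$, this condition is equivalent to $n\mid(k+1)^2$. We assume it from now on, and determine which $\xi\otimes M(\Pi)$ occur.

*1. Poles.*

Let $M(\Pi)=F^{\rm ell}(N)$, with $N$ a module over $\mathcal H_t$. Let $(\lambda_i)$ be the highest weight of $F^{\rm rat}(N)$, whose $L$-operator we write $L^{\rm rat}_N$.

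Write $\lambda_i=\phi\,p_i$, with $\phi$ rational and the $p_i$ monic polynomials of the same degree $\delta$, without a common root. The irreducible Yangian module of highest weight $(u^{-\delta}p_i)$ is a subquotient of a product of $\delta$ evaluation modules. So $L_N^{\rm rat}/\phi$ is a polynomial. It vanishes nowhere, since it has the $p_i$ among its matrix coefficients. Hence $L^{\rm rat}_N$ has order $\min_i\operatorname{ord}_w\lambda_i$ at every $w\in\mathbb C$.

Outside $\Sigma$, both $L_N^{\rm rat}$ and its inverse are regular. By (5.2), the $\lambda_i$ therefore have all their zeros and poles in $\Sigma$, and we regard $\operatorname{div}\lambda_i$ as a divisor on $E$. By prop. 7, the elliptic operator satisfies
$$\operatorname{ord}_wL_N=\min_i\operatorname{ord}_w\lambda_i\qquad(w\in\Sigma).\tag{6.1}$$

The coefficient of $u^{-1}$ in $\operatorname{tr}_UR^{\rm rat}(u-w)$ is $(m-1)\hbar$. So $\prod_i\lambda_i=1+t(m-1)\hbar/u+\cdots$, and
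$$\text{the divisor }\sum_i\operatorname{div}\lambda_i\text{ has degree }0\text{ and sum }-t(m-1)\hbar.\tag{6.2}$$

*2. Multipliers.*

The elliptic operator $L_N$ is a meromorphic morphism $X\otimes M\to X'\otimes M$, where $X'=X_{t(\gamma-\hbar)}$. So $\xi L_N$ has the periodicity of a morphism to $Y\otimes M$ exactly when $\xi=fh$ is an isomorphism
$$X'(D)\longrightarrow Y,\qquad D=\operatorname{div}f.$$
For a given divisor $D$, such an isomorphism exists if and only if the two determinants agree. It is then unique up to a scalar, and it has the form (3.3) by section 1.1.

Put $D_i=D+\operatorname{div}\lambda_i$. We have $mt(\gamma-\hbar)=-t(m-1)\hbar$. By (6.2), the determinants agree if and only if $\sum_iD_i$ is linearly equivalent to $c[0]$. By (6.1), $\xi L_N$ is holomorphic if and only if all the $D_i$ are effective. By (5.2),
$$D_i-D_{i+1}=\Pi_i^{-}-\Pi_i,\tag{6.3}$$
where $\Pi_i^-$ is the translate of $\Pi_i$ by $-\hbar$. Since $\hbar$ has infinite order, the $D_i$ determine $\Pi$, and then $D$.

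It remains to say when effective divisors $D_i$ satisfy (6.3) with effective $\Pi_i$. Moving a point from $x$ to $x+j\hbar$ contributes $[x+\hbar]+\dots+[x+j\hbar]$ to $\Pi_i$. Conversely, (6.3) implies that $D_i$ and $D_{i+1}$ have the same degree on each orbit. The multiplicity of $y$ in $\Pi_i$ is then the number of points of $D_{i+1}$ in $y+\mathbb Z_{\ge0}\hbar$, minus the same number for $D_i$. If all these multiplicities are nonnegative, we match the points of each orbit in increasing order, and each point moves forward. We conclude:

**Theorem 9.** *Let $\tau$ have infinite order, and put $c=\gcd(n,k+1)$, $m=n/c$, $\hbar=n\tau$.*

*(a) If $n$ does not divide $(k+1)^2$, every irreducible finite dimensional representation of $Q_{n,k}(E,\tau)$ is trivial.*

*(b) If $n$ divides $(k+1)^2$, then $\mathbb C^\times$, acting by rescaling the generators, acts freely on the isomorphism classes of nontrivial irreducible finite dimensional representations. The orbits are in bijection with the $m$-tuples of divisors on $E$ which can be written*
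$$D_i=\sum_{j=1}^{c/m}[x_{ij}],\qquad x_{i+1,j}-x_{ij}\in\mathbb Z_{\ge0}\hbar,\qquad\sum_{i,j}x_{ij}=0.$$
*The representations attached to $(D_1,\dots,D_m)$ have the dimension of the Yangian module $M^{\rm rat}(\Pi)$, where $\Pi$ is given by (6.3).*

## 7. Examples

*1. Sklyanin algebras.*

For $k=1$ the condition is $n\mid4$. So for $n=3$ and for all $n\ge5$, the algebra $Q_{n,1}(E,\tau)$ has no nontrivial irreducible finite dimensional representation.

For $n=4$ we have $m=c=2$, $D_1=[x]$ and $D_2=[x+j\hbar]$, with $2x+j\hbar=0$. We find four one-parameter families in each dimension $j+1$, which is the result of [26].

*2. The eight-vertex matrix.*

For $m=2$, the label $\Pi$ is a single effective divisor. It splits uniquely into $\hbar$-strings in general position ([7], ch. 12). By thm. 8, $M(\Pi)$ is equivalent to the tensor product of the modules attached to these strings. A string of length $j$ gives a module of dimension $j+1$. By (6.1), this module can be normalized to have $c=2$, so it is a representation of Sklyanin's algebra.

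Every irreducible solution for Baxter's matrix is therefore, up to a factor (3.3), a product of Sklyanin $L$-operators. For (0.1), this is the description by higher spins and tensor products anticipated in [13].

*3. The case $n=m^2$.*

For $Q_{m^2,mp-1}$ with $p$ prime to $m$, each $D_i$ is one point $x_i$. The integers $(x_{i+1}-x_i)/\hbar$ form a dominant weight of $\mathfrak{sl}_m$, and $M^{\rm rat}(\Pi)$ is an evaluation module. Each dominant weight gives $m^2$ one-parameter families, whose dimension is given by Weyl's formula. There are no other nontrivial irreducible finite dimensional representations.

*4. Characters.*

The nontrivial one-dimensional representations correspond to $D_1=\dots=D_m$. When $n\mid(k+1)^2$ they form, up to rescaling, $m^2$ projective spaces of dimension $c/m-1$. For $Q_{8,3}$ these are four lines.

## References

[1] T. Arakawa, *Drinfeld functor and finite-dimensional representations of Yangian,* Commun. Math. Phys. 205 (1999), 1–18.

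[2] M. Artin, J. Tate, M. Van den Bergh, *Modules over regular algebras of dimension 3,* Invent. Math. 106 (1991), 335–88.

[3] M.F. Atiyah, *Vector bundles over an elliptic curve,* Proc. London Math. Soc. 7 (1957), 414–52.

[4] A.A. Belavin, *Dynamical symmetry of integrable quantum systems,* Nucl. Phys. B 180 (1981), 189–200.

[5] J. Brundan, A. Kleshchev, *Representations of shifted Yangians and finite $W$-algebras,* Mem. Amer. Math. Soc. 196 (2008). The kernel construction of section 4.1 is an elliptic analogue of the translation functors used there.

[6] V. Chari, A. Pressley, *Quantum affine algebras,* Commun. Math. Phys. 142 (1991), 261–83.

[7] V. Chari, A. Pressley, *A guide to quantum groups,* Cambridge Univ. Press (1994).

[8] I.V. Cherednik, *On irreducible representations of elliptic quantum $R$-algebras,* Dokl. Akad. Nauk SSSR 291 (1986), 49–53.

[9] A. Chirvasitu, R. Kanda, S.P. Smith, *Feigin and Odesskii's elliptic algebras,* J. Algebra 581 (2021), arXiv:1812.09550.

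[10] A. Chirvasitu, R. Kanda, S.P. Smith, *Elliptic $R$-matrices and Feigin and Odesskii's elliptic algebras,* Selecta Math. 29 (2023), arXiv:2006.12283.

[11] V.G. Drinfeld, *Degenerate affine Hecke algebras and Yangians,* Funct. Anal. Appl. 20 (1986), 58–60.

[12] V.G. Drinfeld, *A new realization of Yangians and quantized affine algebras,* Sov. Math. Dokl. 36 (1988), 212–6.

[13] B. Enriquez, V.N. Rubtsov, *Quantum groups in higher genus and Drinfeld's new realizations method ($sl_2$ case),* q-alg/9601022.

[14] P. Etingof, O. Schiffmann, *A link between two elliptic quantum groups,* math/9801108.

[15] S. Gautam, V. Toledano Laredo, *Elliptic quantum groups and their finite-dimensional representations,* arXiv:1707.06469.

[16] Z. Hua, A. Polishchuk, *Elliptic bihamiltonian structures from relative shifted Poisson structures,* J. Topology 16 (2023).

[17] S.-J. Kang, M. Kashiwara, M. Kim, *Symmetric quiver Hecke algebras and $R$-matrices of quantum affine algebras,* Invent. Math. 211 (2018), 591–685.

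[18] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Simplicity of heads and socles of tensor products,* Compos. Math. 151 (2015), 377–96.

[19] A. Kleshchev, *Linear and projective representations of symmetric groups,* Cambridge Univ. Press (2005).

[20] G. Lusztig, *Affine Hecke algebras and their graded version,* J. Amer. Math. Soc. 2 (1989), 599–635.

[21] A. Molev, *Yangians and classical Lie algebras,* Amer. Math. Soc. (2007).

[22] A.V. Odesskii, *Elliptic algebras,* Russian Math. Surveys 57 (2002), math/0303021.

[23] A.V. Odesskii, B.L. Feigin, *Sklyanin elliptic algebras,* Funct. Anal. Appl. 23 (1989), 207–14.

[24] A. Polishchuk, *Classical Yang–Baxter equation and the $A_\infty$-constraint,* Adv. Math. 168 (2002), 56–95.

[25] E.K. Sklyanin, *Some algebraic structures connected with the Yang–Baxter equation,* Funct. Anal. Appl. 16 (1982), 263–70, and 17 (1983), 273–84.

[26] S.P. Smith, J.M. Staniszkis, *Irreducible representations of the 4-dimensional Sklyanin algebra at points of infinite order,* J. Algebra 160 (1993), 57–86.

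[27] V.O. Tarasov, *Irreducible monodromy matrices for the $R$-matrix of the XXZ model and local lattice quantum Hamiltonians,* Theor. Math. Phys. 63 (1985), 440–54.

[28] A.V. Zelevinsky, *Induced representations of reductive $p$-adic groups II,* Ann. Sci. École Norm. Sup. 13 (1980), 165–210.
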